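# The Wick square of the planar Gaussian free field determines its sign clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Wick square of the two-dimensional continuum Gaussian free field determines the sign clusters of the field. Equivalently, the renormalised occupation field of the critical Brownian loop soup determines the closures of the loop-soup clusters, and in particular the CLE₄. Given its square, the field is therefore known up to one independent fair sign per cluster. The same holds for the hyperbolic cosine chaos with any subcritical parameter.

## 1. Introduction

Let $h$ be a zero-boundary Gaussian free field (GFF) on a bounded simply connected domain $D$, with covariance $G_D(z,w)\sim\frac1{2\pi}\log\frac1{|z-w|}$. Let $h_\varepsilon$ denote its circle averages. For $\gamma\in(0,2)$ set
$$W(h)=\lim_{\varepsilon\to0}\Big(h_\varepsilon^2-\tfrac1{2\pi}\log\tfrac1\varepsilon\Big),\qquad \mu^\pm_\gamma(h)=\lim_{\varepsilon\to0}\varepsilon^{\gamma^2/2}e^{\pm\gamma\sqrt{2\pi}\,h_\varepsilon}dz,\qquad M_\gamma=\mu_\gamma^++\mu_\gamma^-.$$
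Up to a deterministic function, $W$ is the Wick square $:\!h^2\!:$.

### Previous results

Berestycki, Sheffield and Sun [BSS] proved that $\mu^+_\gamma$ determines $h$. Vihko [V] extended this to general log-correlated fields, and Aru and Junnila [AJ] treated imaginary chaos. In these cases the observable determines the whole field. The observables $W$ and $M_\gamma$ are even, so they lose information, and the problem is to identify what they retain.

This is also a question about the critical Brownian loop soup. Its renormalised occupation field is a multiple of $:\!h^2\!:$ (Le Jan [LJ]), the outer boundaries of its outermost clusters form a CLE₄ (Sheffield and Werner [SW]), and these couplings are compatible with the level lines of $h$ (Qian and Werner [QW]). The following was known.

* The field is a signed sum $h=\sum_k\sigma_k\nu_k$ of measures carried by disjoint *clusters* $C_k$, which are the closures of the loop-soup clusters. The **signed** field $h$ determines them (Aru, Lupu and Sepúlveda [ALS]).
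* The clusters determine $W$; see [ALS], [LQW, §1], and [L2] for all Wick powers.
* $W$ does not determine the trace of the loop soup (Lehmkuehler, Qian and Werner [LQW]).

To our knowledge, it has remained open whether $W$ determines the clusters, or even the outermost CLE₄. On a metric graph the clusters are read off from the zeros of the square. In the continuum, $W$ is a distribution without a sign or a zero set.

### New results

**Theorem 1.** For every $\gamma\in(0,2)$, up to null sets,
$$\sigma(W)=\sigma(M_\gamma)=\sigma\big((C_k)_{k\ge1}\big).$$
Hence the conditional law of $h$ given $W$, or given $M_\gamma$, is that of $\sum_k\sigma_k\nu_k$ with the $\nu_k$ fixed and the $\sigma_k$ independent fair signs.

In the coupling above (see [LQW, §2.1]) this reads as follows.

**Corollary 2.** The renormalised occupation field of the critical Brownian loop soup in $D$ almost surely determines the closures of all its clusters, and hence the associated CLE₄.

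### Outline

The idea of [BSS] is to build from the observable a one-scale estimator of the field with an error of order one, and then to average the error away. Here the estimator sees only $|h|$, and we average it over scales. This locates the level sets of $|h|$ up to a bounded error in the level (§5). A second averaging, along a Brownian path, recovers boundary values and removes the error at high levels (§6). We then lower the level to zero by a continuity argument (§§7–8). Its key input is that the exponent for $\{h>a\}$ and $\{h<-a\}$ to approach a common point exceeds $2$ for every $a>0$ (§§2, 4).

### Conventions and inputs

A *continuum* is a compact connected set with more than one point. We use boundary bumping freely: if $K\subset\Gamma$ are compact and connected, and $V$ is a closed neighbourhood of $K$ that does not contain $\Gamma$, then the component of $\Gamma\cap V$ containing $K$ meets $\partial V$.

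For a disc $D$, let $D_N$ be its metric-graph approximation of mesh $2^{-N}$, with unit resistance on each edge. Let $\varphi_N$ be the zero-boundary GFF on $D_N$. We use standard facts on the GFF and multiplicative chaos [BP], and the following results.

**(I1)** [ALS, Theorems 1, 2]. Almost surely $h=\sum_k\sigma_k\nu_k$. The $C_k$ are disjoint continua in $D$, ordered by diameter, and their diameters tend to $0$. The positive measure $\nu_k$ is supported on $C_k$ and determined by it. The signs are i.i.d., uniform and independent of $(C_k)$. The decomposition is a measurable, conformally covariant function of $h$. The $C_k$ have the law of the closures of the critical loop-soup clusters. In particular, a fixed point a.s. lies in none of them.

**(I2)** [ALS, Theorem 3]. If $\varphi_N\to h$ a.s. in a negative Sobolev space, then the $k$-th sign cluster of $\varphi_N$, its measure and its sign converge in probability to $C_k,\nu_k,\sigma_k$. The sets converge in the Hausdorff metric.

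**(I3)** [L1]. The GFF on a metric graph has the strong Markov property. With zero boundary values, its sign clusters have the law of the clusters of the metric-graph loop soup of intensity $1/2$.

**(I4)** [BSS, Theorem 1.1]. The field $h$ is a measurable function of $\mu_\gamma^+(h)$, and so also of $\mu_\gamma^-(h)$.

We also use two elementary facts. By the Cameron–Martin theorem and Hölder's inequality, for $f\in C_c^\infty(D)$ and $p>1$,
$$\mathbb P(h+f\in E)\le \mathbb P(h\in E)^{1/p}\exp\Big(\frac{\|\nabla f\|_2^2}{2(p-1)}\Big).\tag{1}$$

**(I5)** If $X_n\to X$ in probability and $(X_n,Y_n)\to(X,F(X))$ in law, with $F$ measurable, then $Y_n\to F(X)$ in probability. This follows from Lusin's theorem.

By conformal covariance, it suffices to prove Theorem 1 in the unit disc $\mathbb D$.

## 2. Metric-graph estimates

A *subgraph* $\mathcal G$ of $D_N$ is obtained by removing a closed set with finitely many components and adding the cut points to the boundary $\partial\mathcal G$. Write $\mathcal E$ for Dirichlet energy. Let $\operatorname{cap}(C)$ be the least energy of a function equal to $1$ on $C$ and to $0$ on $\partial\mathcal G$. Let $\mathcal C(\psi)$ be the set of closures of components of $\{\psi>0\}$ that contain a vertex and do not touch $\partial \mathcal G$.

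Formulas of the following type appear in [DPR].

**Lemma 2.1.** Let $\varphi$ be a zero-boundary GFF on $\mathcal G$, and let $m$ be harmonic on $\mathcal G$. Let $v_C$ equal $m$ on $C$, vanish on $\partial\mathcal G$, and be harmonic elsewhere. Then for $F\ge0$,
$$\mathbb E\sum_{C\in\mathcal C(\varphi+m)}F(C)=\mathbb E\sum_{C\in\mathcal C(\varphi)}F(C)\,e^{-\mathcal E(v_C)/2}.$$
If $|m|\ge a$, then $\mathcal E(v_C)\ge a^2\operatorname{cap}(C)$.

*Proof.* The values of $\psi=\varphi+m$ at the interior vertices have density
$$Z^{-1}e^{\mathcal E(m)/2}\prod_e p_{|e|}\big(\psi(e^-),\psi(e^+)\big),$$
where $p$ is the heat kernel and $Z$ does not depend on $m$. Along the edges, $\psi$ consists of Brownian bridges.

A set $C$ is specified by its vertices, its full edges and the positions of its tips. Split each bridge leaving $C$ at its first zero, as seen from each endpoint in $C$. The intensity of $C$ is then a product of three factors:

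* the normalisation $Z^{-1}e^{\mathcal E(m)/2}$;
* an integral over the values on $C$ of killed heat kernels and first-passage densities, which does not involve $m$;
* an unconstrained Gaussian integral over $\mathcal G\setminus C$, equal to $Z_Ce^{-\mathcal E(m-v_C)/2}$ with $Z_C$ independent of $m$.

Since $m$ is harmonic and $v_C$ vanishes on $\partial\mathcal G$, we have $\mathcal E(m-v_C)=\mathcal E(m)+\mathcal E(v_C)$. This gives the formula. For the last claim, use $\min(|v_C|/a,1)$ as a test function. ∎

**Lemma 2.2.** Fix $D$ and $\delta>0$. There are $c_1,c_2>0$ such that, for all large $N$:

(a) on every subgraph, the zero-boundary GFF has on average at most $c_1$ sign clusters of diameter at least $\delta$;

(b) for $a\ge0$, the set $\{\varphi_N>a\}$ has on average at most $c_1e^{-c_2a^2}$ components of diameter at least $\delta$.

*Proof.* By (I1) and (I2), each point of $\overline D$ has a neighbourhood $V$ which, for large $N$, meets a sign cluster of diameter at least $\delta$ with probability at most $1/2$. By (I3) and restriction of the loop soup, the same holds on every subgraph.

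Explore the clusters of the vertices of $V$ one at a time. After each step, what remains is a zero-boundary GFF on a subgraph. So the number of large clusters found is dominated by a geometric variable. A finite cover of $\overline D$ gives (a).

A connected set of diameter at least $\delta$ meets $\gtrsim2^N$ parallel lattice lines, each of which reaches the boundary within $\lesssim 2^N$ edges. Its capacity is therefore bounded below, and (b) follows from (a) and Lemma 2.1. ∎

**Lemma 2.3.** Let $D=B(0,3)$, $a>0$, $\delta\in(0,1)$, $\rho<\delta/100$ and $u\in\mathbb R$. Let $P_N$ be the number of $x\in100\rho\mathbb Z^2\cap B(0,1)$ such that $B(x,7\rho)$ meets a component of $\{\varphi_N+u>a\}$ and a component of $\{\varphi_N+u<-a\}$, both of diameter at least $\delta$. Then
$$\limsup_N\mathbb E P_N\lesssim\rho^{a^2/32},$$
with a constant depending only on $a$ and $\delta$.

*Proof.* By symmetry assume $u\ge0$. Let $C^+$ range over the closures of the components of $\{\varphi_N+u>a\}$ of diameter at least $\delta$, where all components touching the boundary are merged into one. By Lemmas 2.1 and 2.2, the expected number of sets $C^+$ is at most $1+c_1$.

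Condition on one of them, explored from its first vertex or from the boundary. On the complementary subgraph, $\varphi_N+u=\varphi+m$, where $\varphi$ is a zero-boundary GFF and $m\ge0$ is harmonic.

Let $P(C)$ count the grid points $x$ for which $B(x,7\rho)$ meets both $C^+$ and $C$. Apply Lemma 2.1 to $-\varphi-m-a$. The conditional expected contribution of $C^+$ to $P_N$ is at most
$$\mathbb E\sum_{C\in\mathcal C(\varphi),\ \operatorname{diam}C\ge\delta}P(C)\,e^{-a^2\operatorname{cap}(C)/2}.\tag{2}$$

Suppose $x$ is counted by $P(C)$. Each square lattice circuit centred at the vertex nearest $x$, with half-side $k2^{-N}\in[10\rho,\delta/4]$, meets both $C$ and $C^+$. It contributes at least $1/(8k)$ to $\operatorname{cap}(C)$. Summing over $k$ gives $\operatorname{cap}(C)\ge\frac18\log\frac1\rho-O_\delta(1)$. The circuits of half-side at most $20\rho$ are disjoint for different $x$, so also $\operatorname{cap}(C)\gtrsim P(C)$.

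Use each of these two bounds for half of the exponent in (2). Every summand is then $\lesssim\rho^{a^2/32}$, and Lemma 2.2(a) concludes the proof. ∎

## 3. Positive continua

We need a local meaning for the statement that a field is positive along a continuum. For $g\in C_c^\infty(D)$, the clusters of $h+g$ are defined by absolute continuity.

**Proposition 3.1.** To each field $X=h+g$, with $D$ a disc and $g\in C^\infty(D)$, one can associate a family of *$X$-positive* continua in $D$ with the following properties.

(a) If $g$ has compact support, they are the subcontinua of the positive clusters of $X$.

(b) If $g\le g'$ on an open set $U$, then a.s. every $(h+g)$-positive continuum in $U$ is $(h+g')$-positive.

(c) The $X$-positive continua in an open set $U$ are a.s. a function of $X|_U$. This function does not depend on $g$ or $D$, and it commutes with translations and dilations.

(d) Let $U\Subset U'\Subset D$ be open. Let $\chi,\psi\in C_c^\infty(D)$ be nonnegative, with $\chi=1$ on $U'$, $\psi=0$ on $U$, and $\psi=1$ near $\partial U'$. Almost surely, for all large integers $R$, the positive clusters of $h+\chi g-R\psi$ that meet $U$ lie in $U'$.

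(e) For $a\ge0$, call a continuum *$a$-high* if it is $(h-a)$-positive or $(-h-a)$-positive. The family of $a$-high continua is a function of $(C_k)$.

We call the clusters in (d) *local clusters*. By (a) and (b) they are $X$-positive, and every $X$-positive continuum in $U$ lies in one of them.

*Proof.* Let $\varphi_N\to h$ in probability and $g\in C_c^\infty(D)$. Let $g_N$ be the linear interpolation of $g$, possibly modified by a compactly supported function whose energy tends to $0$. The Cameron–Martin densities of $\varphi_N+g_N$ are bounded in $L^2$ and converge jointly with the fields. By (I2) and (I5), the signed clusters of $\varphi_N+g_N$ converge in probability to those of $h+g$. We pass to a subsequence along which this holds a.s. for the countably many $g$ under consideration.

Suppose a cluster as in (d) meets $U$ and leaves $U'$. Then for large $N$ the set $\{\varphi_N>R-\|\chi g\|_\infty\}$ has a component whose diameter is bounded below independently of $R$. Lemma 2.2(b) and Borel–Cantelli give (d).

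Next we show:

$(*)$ A continuum $\Gamma\subset D$ lies in a positive cluster of $h+g$ if and only if it is a Hausdorff limit of connected subsets of $\{\varphi_N+g_N>0\}$.

The "if" part follows from the convergence of the clusters, since $\operatorname{diam}C_k\to0$.

For the converse, take a small $\varepsilon>0$. From a countable family, choose $U\Subset U'$ between the $\varepsilon$- and $3\varepsilon$-neighbourhoods of $\Gamma$. Take $R$ as in (d), with $\chi g=g$. Each $x\in\Gamma$ is a limit of points lying in connected subsets of $U\cap\{\varphi_N+g_N>0\}$ of diameter at least $\varepsilon/2$. So $x$ lies in a positive cluster of $h+g-R\psi$ of diameter at least $\varepsilon/2$.

These clusters are finitely many, closed and disjoint, so one of them contains $\Gamma$. It lies in $U'$, and it is a limit of connected subsets of $\{\varphi_N+g_N>0\}$. Letting $\varepsilon\to0$ proves $(*)$.

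For general $g$, call $\Gamma$ positive if it lies in a positive cluster of $h+\chi g$, where the cutoff $\chi$ equals $1$ near $\Gamma$. By $(*)$ this does not depend on $\chi$, and (a) and (b) hold.

For (c), let $U_0\Subset U$. By (b), the family of positive continua in $U_0$ is a.s. invariant under shifts of $h$ by elements of $C_c^\infty(D\setminus\overline{U_0})$. By ergodicity of Cameron–Martin shifts, it does not depend on the zero-boundary part of $h$ in $D\setminus\overline{U_0}$. So it is a function of $X|_U$, and by (a) the function is the same for all $g$.

For discs $V\subset D$, write $\varphi_N=\varphi_N^V+\mathfrak h_N$ by the Markov property. Couple the independent summands so that they converge a.s. to $h^V$ and $\mathfrak h$. The discrete harmonic functions $\mathfrak h_N$ then converge locally uniformly in $V$, together with their discrete gradients. Apply $(*)$ in $D$, and apply it in $V$ conditionally on $(\mathfrak h_N)$ with $g_N=\chi\mathfrak h_N$. The two definitions agree, which proves independence of the domain. Covariance follows from (I1).

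For (e), flip the sign of the $k$-th cluster of $\varphi_N$. This preserves both $|\varphi_N|$ and the law of $\varphi_N$, and the flipped fields converge to $h-2\sigma_k\nu_k$. By $(*)$, flipping $\sigma_k$ does not change the $a$-high continua. Now apply Kolmogorov's zero–one law conditionally on $(C_k)$. ∎

Subcontinua of positive continua are positive, and so is the union of two positive continua that intersect.

**Lemma 3.2.**

(a) For $a\ge0$, the $a$-high continua are the subcontinua of a family of disjoint continua, called the *$a$-clusters*. Each lies in some $C_k$ and has its sign. The expected number of $a$-clusters of diameter at least $\delta$ is finite.

(b) Clusters, local clusters and $a$-clusters are path-connected.

(c) Let $X=h+g$, with $g,\chi\in C_c^\infty(D)$ and $\chi\ge0$. As $\eta\to0$, the signed clusters of $X+\eta\chi$ converge in probability to those of $X$. For $r>0$, the following holds with probability tending to $1$ as $\eta\downarrow0$. Distinct positive clusters of $X$ of diameter at least $r$ lie in distinct positive clusters of $X+\eta\chi$, and every positive cluster of $X+\eta\chi$ of diameter at least $2r$ contains one of them.

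(d) Fix $\delta>0$, a compact subset of $D$ and an annulus compactly contained in $D$. Almost surely, for all large $u$, the compact set contains no $(h-u)$-positive continuum of diameter at least $\delta$, and the annulus contains an $(h+u)$-positive *circuit*, meaning a continuum that separates its two boundary circles.

*Proof.* (a) The positive $a$-clusters in $C_k$ are the positive clusters of $h-a\chi$ in $C_k$, where $\chi\ge0$ equals $1$ near $C_k$. The bound follows from Lemma 2.2 and Fatou's lemma.

(b) Let $x$ lie in a positive cluster $C$, and take small neighbourhoods $U\Subset U'$ of $x$. A neighbourhood of $x$ in $C$ is covered by local clusters whose diameters are bounded below. These are finitely many, closed and disjoint. So the one containing $x$ is a connected neighbourhood of $x$ in $C$, contained in $U'$. Thus $C$ is a locally connected continuum, hence path-connected. The other cases follow by absolute continuity.

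(c) The law of $X+\eta\chi$ tends to that of $X$ in total variation, so (I5) gives the convergence. Choose $k_0$ such that the $k_0$-th cluster of $X$ has diameter less than $r/2$. With high probability the first $k_0$ clusters keep their signs, and move by much less than $r$ and much less than their mutual distances. Each positive cluster of $X$ lies in a positive cluster of $X+\eta\chi$. If its diameter is at least $r$, that must be the cluster with the same index. Both assertions follow.

(d) The first assertion follows from Lemma 2.2(b). The event that an $(h+u)$-positive circuit exists for some $u$ is invariant under shifts in $C_c^\infty(D)$, so it has probability $0$ or $1$. With positive probability the loop soup contains a loop going around the annulus, whose cluster has positive sign. So the probability is $1$. ∎

## 4. Events that occur at many scales

From now on $h$ is a GFF on $\mathbb D$. Take $\kappa\le1/8$ and $\rho\le\kappa/1000$, and put $r_j=\rho^j$. When $B(y,r_j)\subset\mathbb D$, let $X_{y,j}=h(y+r_j\,\cdot)$.

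An *annular event* $E$ is a measurable set of fields that is determined by the restriction to $\{2\rho<|z|<\kappa\}$. Define
$$q(E)=\sup_{u\in\mathbb R}\mathbb P(h+u\in E),\qquad \mathcal N_n(E)=\max_{y\in r_{n+1}\mathbb Z^2}\#\{1\le j\le n:\ B(y,r_j)\subset\mathbb D,\ X_{y,j}\in E\}.$$
The next lemma is a form of the independence across scales used in [MQ, GM], in which we keep track of the exponent.

**Lemma 4.1.** There is an absolute constant $c_0$ such that, for $p\in(1,2]$ and $\beta\in(0,1]$,
$$\mathbb P(\mathcal N_n(E)\ge\beta n)\le c_0\,2^n\rho^{-2n-2}\Big(q(E)^{\beta n/p}\rho^{-c_0\kappa^2n/(p-1)}+\rho^{3n}\Big).$$
In particular, if $q(E)$ is small enough in terms of $\kappa,\rho,\beta$, then a.s. $\mathcal N_n(E)<\beta n$ for all large $n$.

*Proof.* Fix $y$, and consider only indices $j\le n$ with $B(y,r_j)\subset\mathbb D$. Let $\mathcal F_j$ be generated by $h$ outside $B(y,r_j)$. Given $\mathcal F_j$, the field $X_{y,j}$ is a GFF on $\mathbb D$ plus a harmonic function $\mathfrak h_j$. Put $\Theta_j=\sup_{|z|\le1/2}|\mathfrak h_j(z)-\mathfrak h_j(0)|$.

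Cutting off $\mathfrak h_j-\mathfrak h_j(0)$ between radii $\kappa$ and $2\kappa$ gives a function of energy $\lesssim\kappa^2\Theta_j^2$. By (1),
$$\mathbb P(X_{y,j}\in E\mid\mathcal F_j)\le q(E)^{1/p}e^{c\kappa^2\Theta_j^2/(p-1)}.$$
The event on the left belongs to $\mathcal F_{j+1}$. Successive conditioning gives, for every set $J$ of indices and every $s>0$,
$$\mathbb P(X_{y,j}\in E\text{ for all }j\in J)\le q(E)^{|J|/p}e^{c\kappa^2s/(p-1)}+\mathbb P\Big(\sum_j\Theta_j^2>s\Big).$$

The harmonic part of $h$ in $B(y,r_j)$ is a sum over $i\le j$ of independent increments. The $i$-th increment is harmonic in $B(y,r_i)$. Its oscillation $\xi_i$ on $B(y,r_i/2)$ has a Gaussian tail with absolute constants (compare [BSS, Lemma 2.1]). Gradient estimates give $\Theta_j\lesssim\sum_{i\le j}\rho^{j-i}\xi_i$, and so $\sum\Theta_j^2\lesssim\sum\xi_i^2$.

The last probability is therefore at most $e^{c'n-s/c'}$. Take $s$ to be a large multiple of $n\log(1/\rho)$, and sum over $y$ and $J$. ∎

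**Lemma 4.2.** Let $a>0$. Let $E_a$ be the event that $\{6\rho\le|z|\le\kappa/32\}$ is crossed both by an $(X-a)$-positive continuum and by a $(-X-a)$-positive continuum. There exist $\kappa,\rho$ and $\theta\in(0,1/10)$ such that
$$\mathbb P\big(\mathcal N_n(E_a)\ge(1-4\theta)n\big)\lesssim4^{-n}.$$

*Proof.* Let $\hat h$ be a GFF on $B(0,3)$. By Lemma 2.3 with $\delta=\kappa/100$, by $(*)$ and by Fatou's lemma, for small $\rho$,
$$\sum_{x\in100\rho\mathbb Z^2\cap\mathbb D}\mathbb P\big(\hat h(x+\cdot)+u\in E_a\big)\lesssim_{a,\kappa}\rho^{a^2/32}.$$
On $B(x,1)$, the field $\hat h$ is a zero-boundary GFF plus an independent harmonic function. With probability at least $1/2$, that function is bounded on $B(x,3/4)$ by an absolute constant. By (1), each summand is $\gtrsim_p\mathbb P(h+u\in E_a)^p$. Therefore
$$q(E_a)^p\lesssim_{a,\kappa,p}\rho^{2+a^2/32}\qquad\text{for every }p>1.$$
Put $\zeta=a^2/100$. For every $\kappa$, it follows that $q(E_a)\le\rho^{2+\zeta}$ when $\rho$ is small enough.

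Now choose $\theta$ and $p$ with $(2+\zeta)(1-4\theta)/p\ge2+\zeta/2$. Then choose $\kappa$ with $c_0\kappa^2/(p-1)\le\zeta/4$. Finally take $\rho$ small and apply Lemma 4.1. ∎

## 5. Estimating $|h|$ from $W$

In this section $\kappa=1/8$ and $\rho=1/8000$. Let $f$ be a smooth radial probability density supported in $\mathbb A=\{\kappa/4<|z|<\kappa/2\}$. Put $f_{x,j}=r_j^{-2}f((\cdot-x)/r_j)$, and
$$m_j(x)=(h,f_{x,j}),\qquad Y_j(x)=\Big((W,f_{x,j})+\tfrac1{2\pi}\log\tfrac1{r_j}\Big)_+^{1/2}.$$

**Lemma 5.1.** There is a constant $\Lambda>0$ with the following property. Fix $t\ge0$. Almost surely, for every compact $Z\subset\mathbb D$, all large $n$ and all $x\in Z$, at least three quarters of the indices $j\in[n,2n)$ satisfy:

1. $\big|Y_j(x)-|m_j(x)|\big|\le\Lambda$;
2. for $s=\pm1$, if $x$ lies on an $(sh-t)$-positive continuum of diameter at least $r_j$, then $s\,m_j(x)\ge t-\Lambda$;
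3. if $|m_j(x)|\ge t+\Lambda$, then a $t$-high circuit in $B(x,r_j)$ surrounds $x$.

*Proof.* For a field $X$ and $|z|\le\rho$, put $m=(X,f(\cdot-z))$ and $w=(W(X),f(\cdot-z))$. Let $E$ be the annular event that, for some such $z$ and some sign $s$, one of the following occurs:

* $|w-m^2|>\Lambda^2$;
* an $(sX-t)$-positive continuum crosses $\mathbb A$, and $sm<t-\Lambda$;
* $sm\ge t+\Lambda$, and $\mathbb A$ contains no $(sX-t)$-positive circuit.

For $X=h+u$, neither $w-m^2$ nor $m-u$ depends on $u$, and both are continuous in $z$. Suppose $|m-u|\le\Lambda/2$ for all $z$. The second alternative then gives an $(sh-\Lambda/2)$-positive crossing of $\mathbb A$. The third implies that $\mathbb A$ contains no $(sh+\Lambda/2)$-positive circuit.

By Lemma 3.2(d), $q(E)\to0$ as $\Lambda\to\infty$, uniformly in $t$. Apply Lemma 4.1 with $\beta=1/8$, with $2n$ in place of $n$, and with $y$ the grid point nearest to $x$. The three properties follow, because $W(X_{y,j})=W(y+r_j\,\cdot)+\frac1{2\pi}\log\frac1{r_j}$. ∎

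Call a continuum $\Gamma\subset\mathbb D$ *$b$-certified* if there is $n_0$ such that, for all $n\ge n_0$ and all $x\in\Gamma$, we have $Y_j(x)\ge b$ for at least half of the indices $j\in[n,2n)$. This depends only on $W$ in an arbitrarily small neighbourhood of $\Gamma$. The property passes to subcontinua and to unions of two intersecting continua.

**Corollary 5.2.** Fix $t\ge0$. Almost surely:

(a) every $t$-high continuum is $(t-2\Lambda)$-certified;

(b) every $(t+2\Lambda)$-certified continuum is $t$-high;

(c) $\mu_\gamma^-(h)$ gives zero mass to every positive cluster.

*Proof.* Part (a) follows from properties 1 and 2.

For (b), let $\Gamma$ be $(t+2\Lambda)$-certified. By properties 1 and 3, each point of $\Gamma$ is surrounded by arbitrarily small $t$-high circuits. So $\Gamma$ meets some $t$-cluster $C$. If $\Gamma\not\subset C$, then $\Gamma$ contains a boundary point $x$ of some component $O$ of $\mathbb C\setminus C$. A small $t$-high circuit around $x$ meets both $C$ and $O$. This is impossible, because a $t$-high continuum that meets $C$ lies in $C$.

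For (c), $\mu^-_\gamma$-almost every point $x$ is a thick point of $-h$, so $m_j(x)\to-\infty$. On a positive cluster this contradicts property 2. ∎

## 6. From approximate to exact recovery

Fix two GFFs $h,h'$ on $\mathbb D$, coupled in any way such that $W(h)=W(h')$ a.s. Consider the statement

$\mathsf S(a)$: almost surely, $h$ and $h'$ have the same $a$-high continua.

Our goal is $\mathsf S(0)$.

A *local family* is a measurable assignment $h\mapsto\mathcal L(h)$ of a finite set of continua such that:

* **(L1)** $\mathbb E\,\#\mathcal L(h)<\infty$;
* **(L2)** for each open $U$, the set $\{L\in\mathcal L(h):L\subset U\}$ is a.s. a function of $h|_U$;
* **(L3)** each $L\in\mathcal L(h)$ lies in a positive cluster of $h$.

**Proposition 6.1.** Let $\mathcal L$ be a local family and $t\ge0$. Almost surely, for every $L\in\mathcal L(h)\cap\mathcal L(h')$, a subcontinuum of $L$ is $(h-t)$-positive if and only if it is $(h'-t)$-positive.

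*Proof.* Consider the finite measures
$$Q=\mathbb E\sum_{L\in\mathcal L(h)}\delta_{(L,h)},\qquad \tilde Q=\mathbb E\sum_{L\in\mathcal L(h)\cap\mathcal L(h')}\delta_{(L,h,h')}.$$
The marginals of $(L,h)$ and of $(L,h')$ under $\tilde Q$ are both dominated by $Q$. Let $T$ be the family of $(h-t)$-positive subcontinua of $L$, and let $O=\mathbb D\setminus L$. Primes denote the corresponding objects for $h'$.

*Step 1: the Markov property under $Q$.* We follow the local set construction of [SS]. Let $F_k$ be the union of the closed dyadic squares of side $2^{-k}$ that meet $L$. For deterministic $F$, write $h=h_F+h^F$, where $h^F$ is the zero-boundary part in $\mathbb D\setminus F$.

By (L2) and Proposition 3.1(c), the pairs $(L,T)$ with $F_k=F$ are determined by $h_F$. So under $Q$, given $(L,T,h_{F_k})$, the field $h^{F_k}$ is a zero-boundary GFF on $\mathbb D\setminus F_k$.

Given $L$, these fields have the joint law of the projections of a GFF on $O$ onto increasing subdomains that exhaust $O$. So they converge, to a field $g$. Put $h_L=h-g=\lim h_{F_k}$. Passing to the limit, given $(L,T,h_L)$ the field $g$ is a zero-boundary GFF on $O$. Moreover $H:=h_L|_O$ is harmonic.

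*Step 2: $H\ge0$.* Fix $i$. Consider the set of triples $(L,T,h_L)$ with $L\in\mathcal L(h)$ and $L\subset C_i$. It depends only on $h$ in an arbitrarily small neighbourhood of $C_i$, so it is unchanged when one other sign is flipped. By Kolmogorov's zero–one law, it is a function of $((C_k)_k,\sigma_i)$.

Given these data, $h$ is symmetric about $\sigma_i\nu_i$. By (L3), for every test function $f\ge0$,
$$Q\big((h,f)\ge0\mid L,T,h_L\big)\ge\tfrac12.$$
If $f\ne0$ is supported in $O$, then $(h,f)$ is conditionally a nondegenerate Gaussian with mean $(H,f)$. Hence $(H,f)\ge0$.

*Step 3: $H=H'$, $\tilde Q$-a.e.* Let $:\!g^2\!:$ be the centred Wick square of $g$ on $O$. The centring depends only on $O$, so $W(h)=W(h')$ gives
$$H^2-H'^2=\big(:\!g'^2\!:+2H'g'\big)-\big(:\!g^2\!:+2Hg\big)\quad\text{on }O.\tag{3}$$

Write $d(y)=\operatorname{dist}(y,\partial O)$, and consider only points with $d\le\operatorname{diam}L$. Since $L$ is connected, the Beurling estimate gives
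$$G_O(z,w)\lesssim\log\frac{2d(y)}{|z-w|}\ \text{ for }z,w\in B\big(y,\tfrac{d(y)}2\big),\qquad G_O(z,w)\lesssim\Big(\frac{d(w)}{d(z)}\Big)^{1/2}\ \text{ if }d(w)\le \tfrac{d(z)}4.\tag{4}$$
Let $\|X\|_y$ be the supremum of $|(X(y+d(y)\,\cdot),f)|$ over $f\in C_c^\infty(B(0,\frac12))$ with $\|f\|_{C^2}\le1$. It is bounded by an $H^{-2}$ norm. By (4), $\|g\|_y$ and $\|\!:\!g^2\!:\!\|_y$ have bounded conditional second moments under $Q$.

Let $f_y$ be a rescaled smooth radial probability density supported in $B(y,d(y)/2)$. Test (3) against $f_y/(1+H+H')$. By Step 2 and Harnack's inequality, the functions
$$\frac1{1+H+H'},\qquad\frac H{1+H+H'},\qquad\frac{H'}{1+H+H'}$$
have bounded $C^2$ norms after rescaling. By the mean value property, the tested left side differs from $(H-H')(y)$ by at most $1$. Hence
$$|H-H'|(y)\lesssim1+\|g\|_y+\|g'\|_y+\|\!:\!g^2\!:\!\|_y+\|\!:\!g'^2\!:\!\|_y.\tag{5}$$

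Run an independent Brownian motion from a rational point $x\in O$. For large $k$, let $y_k$ be its position when $d$ first equals $2^{-k}$. Given the fields, $H(y_k)$ and $H'(y_k)$ are nonnegative martingales, with finite limits $H_\infty$ and $H'_\infty$. By (5) and monotone convergence, their difference is bounded in $L^2$, $\tilde Q$-a.e. So $(H-H')(x)$ is the conditional mean of $H_\infty-H'_\infty$, and it suffices to show that $H_\infty=H'_\infty$.

Fix $\lambda\in(0,\frac12)$. Let $f_k$ be a fixed smooth probability density, rescaled to $B(y_k,\lambda2^{-k})$. Work under $Q$, and condition on $(L,h_L)$ and on the Brownian motion. The variables $(:\!g^2\!:+2Hg,f_k)$ are then centred. By (4), their covariances are
$$\lesssim_\lambda\big(1+\sup_kH(y_k)\big)^2\,2^{-|k-l|/2}.$$
So their Cesàro means tend to $0$ in $Q$-measure, and hence in $\tilde Q$-measure. The same holds with primes.

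By (3), the Cesàro means of $(H^2-H'^2,f_k)$ tend to $0$. Harnack's inequality now gives $|H_\infty^2-H_\infty'^2|\lesssim\lambda(H_\infty^2+H_\infty'^2)$. Letting $\lambda\to0$ gives $H_\infty=H'_\infty$.

*Step 4: conclusion.* Let $\tilde g$ be a fresh zero-boundary GFF on $O$, and put $\tilde h=h_L+\tilde g$ and $\tilde h'=h'_L+\tilde g$. By Step 1, the laws of $(L,T,\tilde h)$ and of $(L,T',\tilde h')$ are dominated by the $Q$-law of $(L,T,h)$. This has three consequences:

* the laws of $\tilde h$ and $\tilde h'$ are absolutely continuous with respect to that of the GFF;
* $L$ lies in a positive cluster of each;
* $T$ and $T'$ are the families of $(\tilde h-t)$-positive and $(\tilde h'-t)$-positive subcontinua of $L$, respectively.

By Step 3, $\tilde h=\tilde h'$ on $O$, so $\mu_1^-(\tilde h)$ and $\mu_1^-(\tilde h')$ agree on $O$. By Corollary 5.2(c), neither measure charges $L$. They are therefore equal, and (I4) gives $\tilde h=\tilde h'$. Hence $T=T'$. ∎

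Since $W$ is even, the proposition applies to all four pairs $(\pm h,\pm h')$.

To verify (L2), it suffices to compare two GFFs that agree on $U$. They have the same positive continua in $U$ at each fixed level. By boundary bumping, they also have the same signed $a$-clusters contained in $U$.

**Proposition 6.2.** $\mathsf S(8\Lambda)$ holds.

*Proof.* For a $4\Lambda$-cluster $K$, let $L(K)$ be the closure of the union of all $2\Lambda$-certified continua that contain $K$. By Corollary 5.2, $K$ is itself $2\Lambda$-certified, and $L(K)$ lies in the cluster containing $K$. Let $\mathcal L_\delta(h)$ consist of the sets $L(K)$, for positive $4\Lambda$-clusters $K$ of diameter at least $\delta$. Then (L1) and (L3) hold.

For (L2), suppose that $L(K)\subset U$, and consider a second field that agrees with $h$ on $U$. The certified continua in $U$ are the same for both fields. If a certified continuum of the second field contained $K$ and left $U$, boundary bumping would give a certified continuum in $U$ that contains $K$ and leaves $L(K)$. This is impossible, so both fields give the same set $L(K)$.

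Now let $\Gamma$ be $8\Lambda$-high for $h$. It is $6\Lambda$-certified, so it lies in a $4\Lambda$-cluster $K$ of $h$ and in a $4\Lambda$-cluster $K'$ of $h'$. These two clusters are $2\Lambda$-certified and intersect, so $L(K)=L(K')$.

If $s,s'$ are their signs, this set belongs to $\mathcal L_\delta(sh)\cap\mathcal L_\delta(s'h')$ for small rational $\delta$. By Proposition 6.1, $\Gamma$ is $8\Lambda$-high for $h'$. The converse is symmetric. ∎

## 7. Lowering the level

**Proposition 7.1.** For every $a>0$ there is $t\in(0,a)$ such that $\mathsf S(a)$ implies $\mathsf S(t)$.

Fix $a>0$, and take $\kappa,\rho,\theta$ from Lemma 4.2. Put
$$A_j(x)=\{z:5r_{j+1}\le|z-x|\le\kappa r_j/4\}.$$
An *$n$-chain* is a sequence $K_0,G_1,K_1,\dots,G_\ell,K_\ell$, with $\ell\ge0$, such that:

* the $K_i$ are $a$-clusters, of either sign;
* each *gap* $G_i$ is a compact connected set that meets $K_{i-1}$ and $K_i$;
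* with $S=\bigcup G_i$, for every $x\in S$ at most $\theta n$ of the annuli $A_1(x),\dots,A_n(x)$ meet $S$.

An annulus that misses $S$ is called *free*. Initial segments of $n$-chains are $n$-chains. Every point of $S$ has a free annulus of index at least $n/2$, so gaps have diameter at most $10\rho^{n/2}$. Gaps can be thickened to finite unions of dyadic squares, so events about chains are measurable.

We show that chains cannot leave a cluster, and that they fill the $t$-clusters when $t$ is close to $a$.

### 7.1 Chains cannot leave a cluster

**Lemma 7.2.** Almost surely the following holds. Let $K$ be an $a$-cluster, let $C$ be the cluster containing it, and let $\delta>0$. For all large $n$, every $n$-chain starting from $K$ stays within distance $\delta$ of $C$.

*Proof.* Let $F_n$ be the event that there exist $y\in r_{n+1}\mathbb Z^2$, a cluster $C$, and at least $(1-4\theta)n$ indices $j\le n$ with the following property: $B(y,r_j)\subset\mathbb D$, and the annulus $\{6r_{j+1}\le|z-y|\le\kappa r_j/32\}$ is crossed by two $a$-high continua, one in $C$ and one in another cluster.

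By Proposition 3.1(e), $F_n$ depends only on the unsigned clusters. Condition on these, and on $F_n$ choose witnesses. With probability at least $2^{-n-1}$, the cluster $C$ is positive and the at most $n$ other clusters involved are negative. In that case $\mathcal N_n(E_a)\ge(1-4\theta)n$. Lemma 4.2 gives $\mathbb P(F_n)\lesssim2^{-n}$, so a.s. $F_n$ fails for all large $n$.

Since gaps are small, it suffices to exclude chains from $K$ whose last cluster $K_\ell$ has a point at distance at least $\delta$ from $C$. We show that for large $n$ such a chain forces $F_n$.

Call an $a$-cluster *$j$-long* if its diameter is at least $\kappa r_j/16$. Put $j_1=\lceil2\theta n\rceil$. For large $n$, $K_0=K$ is $j_1$-long.

*Some $K_i\not\subset C$ is $j_1$-long.* This is clear if $\operatorname{diam}K_\ell\ge\delta/2$. Otherwise take $x\in G_\ell\cap K_\ell$, which is at distance at least $\delta/2$ from $C$. There is a free annulus $A_j(x)$ with $j\le2\theta n$ and $r_j<\delta/2$. Each gap lies either in its inner disc or outside its outer circle. The gap $G_1$ lies outside, and $G_\ell$ lies inside. So some $K_i$ crosses the annulus. It is $j_1$-long, and it is not in $C$.

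*Nested intervals.* For $j=j_1,\dots,n$ choose decreasing intervals $[u_j,v_j]$ of indices such that:

* $K_{u_j}\subset C$ and $K_{v_j}\not\subset C$, and both are $j$-long;
* no $K_i$ with $u_j<i<v_j$ is $j$-long.

This is possible by induction. List the $j$-long clusters in the previous interval, and take two consecutive ones of which the first is in $C$ and the second is not.

Take $x\in G_{u_n+1}$. Suppose that $j\in[j_1,n]$ and that $A_j(x)$ is free. Consecutive gaps among $G_{u_j+1},\dots,G_{v_j}$ are at distance less than $\kappa r_j/16$, which is less than the width of $A_j(x)$. So all these gaps lie in $B(x,5r_{j+1})$. Both $K_{u_j}$ and $K_{v_j}$ therefore meet this ball.

Let $y\in r_{n+1}\mathbb Z^2$ be nearest to $x$. Being $j$-long, both clusters cross the annulus in the definition of $F_n$. Also $B(y,r_j)\subset\mathbb D$ for large $n$, since $y$ is within $6r_{j+1}$ of the compact set $C$. There are at least $(1-4\theta)n$ such indices $j$, so $F_n$ occurs. ∎

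### 7.2 Chains fill the clusters of a slightly lower level

Let $X$ be a field, $t<a$ and $r>0$. Call a point $z$ *$r$-large* if it lies on an $(X-a)$-positive continuum of diameter at least $r$. Such a continuum can be taken inside $\overline B(z,r)$.

Write $z\leftrightarrow_sz'$ if $z=z'$, or if $z$ and $z'$ are joined by a path of diameter at most $s$ whose image is $(X-t)$-positive.

Call $z$ *$r$-bad* if it lies on an $(X-t)$-positive continuum of diameter at least $2r$, and one of the following fails:

* **(G1)** there is an $r$-large $z'$ with $z\leftrightarrow_{10r}z'$;
* **(G2)** any $r$-large $z',z''$ with $z\leftrightarrow_{11r}z'$ and $z\leftrightarrow_{11r}z''$ lie on a common $(X-a)$-positive continuum in $B(z,20r)$.

**Lemma 7.3.** Let $q_0>0$. For $t$ close enough to $a$, there is an annular event $E$ with $q(E)\le q_0$, outside which $\{3\rho\le|z|\le\kappa/2\}$ contains no $\rho^2$-bad point.

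*Proof.* Put $r=\rho^2$ and $X=h+u$, and assume $\eta:=a-t\le1$. We give three sufficient conditions for the absence of bad points. Each depends only on the field within distance $20r$ of the region. We let $E$ be the event that all three fail.

*Very negative $u$.* By Lemma 3.2(d), with high probability there is no $(X-a+1)$-positive continuum of diameter at least $r$ near the region. Then no point is bad.

*Very positive $u$.* By Lemma 3.2(d), with high probability each annulus $\{0.25r<|z-w|<0.26r\}$, with $w\in\frac r{10}\mathbb Z^2$ near the region, contains an $(X-a)$-positive circuit. Circuits with neighbouring centres intersect. So those centred in $B(z,15r)$ form a single $(X-a)$-positive continuum in $B(z,20r)$. It meets every continuum of diameter at least $r$ through a point of $\overline B(z,11r)$, which gives (G2). Applying this to a path-connected local cluster of $X-t$ through $z$ gives (G1).

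Both estimates are uniform in $t$, and they deal with $|u|\ge u_0$ for some $u_0$.

*Bounded $u$.* By (1), it suffices to treat $u=0$. Cover the region by finitely many balls $B(w,r)$ centred in it. For each $w$ consider the two pairs
$$(U,U')=\big(B(w,4r),B(w,5r)\big)\quad\text{and}\quad(U,U')=\big(B(w,14r),B(w,15r)\big).$$
For each pair put $X_\eta=h-(a-\eta)\chi-R\psi$, as in Proposition 3.1(d). Choose $R$ so that, with high probability, the positive clusters of $X_1$ that meet $U$ lie in $U'$. By monotonicity the same then holds for $X_0$ and $X_\eta$. Then choose $\eta$ so small that, with high probability, the local clusters of $X_0$ and $X_\eta$ satisfy the conclusion of Lemma 3.2(c).

Let $z\in B(w,r)$ lie on an $(X-t)$-positive continuum of diameter at least $2r$. For the first pair, $z$ lies in a local cluster of $X_\eta$ of diameter between $2r$ and $10r$. This cluster is path-connected and contains a positive cluster of $X_0$ of diameter at least $r$. This gives (G1).

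For the second pair, the points $z',z''$ in (G2) lie in local clusters of $X_0$ of diameter at least $r$. Both of these lie in the same cluster of $X_\eta$, so they coincide. This gives (G2). ∎

**Lemma 7.4.** There is $t\in(0,a)$ such that a.s. the following holds for every $t$-cluster $C$. The $a$-clusters contained in $C$ have dense union in $C$, and any two of them are joined by an $n$-chain for all large $n$.

*Proof.* By Lemmas 4.1 and 7.3, choose $t$ so that a.s. $\mathcal N_n(E)<\theta n/2$ for large $n$. By symmetry assume that $C$ is positive. Rescaling, and using the grid point nearest to $x$, we obtain:

$(**)$ For large $n$ and every $x\in C$, at most $\theta n/2+O(1)$ indices $j\le n$ are such that an $r_{j+2}$-bad point lies within $12r_{j+2}$ of $A_j(x)$.

The $O(1)$ term depends only on $C$.

For $x\in C$, the set $C$ crosses all small annuli $A_j(x)$. By $(**)$ and (G1), there are points of positive $a$-clusters in $C$ arbitrarily close to $x$. This proves density.

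Let $K,K'\subset C$ be $a$-clusters. Choose $j_0$ with $2r_{j_0}$ smaller than both diameters. Start with the sequence $K,G,K'$, where $G$ is a path in $C$ from $K$ to $K'$. We refine the gaps successively at the scales $r=r_j$, for $j=j_0,\dots,n+2$. Before each refinement, every gap is a path in $C$ with $r$-large endpoints.

To refine a gap, cut it at points $z_0,\dots,z_k$ into pieces of diameter at most $r$. *Mark* the two endpoints, and all the $z_i$ that are not $r$-bad. Give each marked point an $r$-large *anchor*. An endpoint is its own anchor, and the other anchors come from (G1). Now consider two consecutive marked points.

* Suppose they are adjacent and one of them is not bad. By (G2), their anchors lie in the same $a$-cluster, and we use this cluster as a link.
* Otherwise, every piece between them has a bad endpoint. We form a new gap from these pieces and the two paths to the anchors.

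Every new gap is a path in $C$ with $r$-large endpoints. Each of its points lies within $11r$ of an $r$-bad point of the old gap. Consecutive gaps are linked by $a$-clusters.

Let $S$ be the union of the final gaps. For each $j\in[j_0,n+2]$, every point of $S$ is within $11(r_j+r_{j+1}+\cdots)\le12r_j$ of an $r_j$-bad point. By $(**)$, for $x\in S$ the number of annuli $A_j(x)$, $j\le n$, that meet $S$ is at most $j_0+\theta n/2+O(1)$. For large $n$ this is at most $\theta n$, so we have built an $n$-chain. ∎

### 7.3 Proof of Proposition 7.1

For an $a$-cluster $K$, let $L_n(K)$ be the union of all $n$-chains starting from $K$, gaps included. Put
$$L(K)=\bigcap_{m}\overline{\bigcup_{n\ge m}L_n(K)}.$$
This is a continuum containing $K$. It depends only on $K$ and on the unsigned $a$-clusters. By Lemma 7.2 it lies in the cluster containing $K$. By Lemma 7.4 it contains the $t$-cluster containing $K$.

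Let $\mathcal L_\delta(h)$ consist of the sets $L(K)$, for positive $a$-clusters $K$ of diameter at least $\delta$. Then (L1) and (L3) hold.

For (L2), suppose that $L(K)\subset U$, and consider a second field that agrees with $h$ on $U$. For large $n$, the $10\rho^{n/2}$-neighbourhood of $L_n(K)$ lies in $U$. So every $n$-chain from $K$ for $h$ is an $n$-chain for the second field.

Conversely, take an $n$-chain from $K$ for the second field, and suppose inductively that $K_0,\dots,K_{i-1}$ are $a$-clusters of $h$. Then $G_i\subset U$. A small subcontinuum of $K_i$ that meets $G_i$ lies in some $a$-cluster $K^*$ of $h$. The sequence $K_0,\dots,K_{i-1},G_i,K^*$ is an $n$-chain for $h$, so $K^*\subset U$. Hence $K^*$ is also an $a$-cluster of the second field, and $K^*=K_i$. The two fields therefore give the same set $L(K)$, which proves (L2).

Now assume $\mathsf S(a)$. Let $C$ be a $t$-cluster of $h$, and let $K\subset C$ be an $a$-cluster. Then $K$ is an $a$-cluster of $h'$ as well, and $L(K)\supset C$ is the same set for both fields. If $s,s'$ are the signs of $K$ for the two fields, then $L(K)\in\mathcal L_\delta(sh)\cap\mathcal L_\delta(s'h')$ for small rational $\delta$. By Proposition 6.1, $C$ is $t$-high for $h'$. The converse is symmetric. ∎

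## 8. Proof of Theorem 1

### $W$ determines the clusters

Let $a_*$ be the infimum of the $a\ge0$ for which $\mathsf S(a)$ holds. It is finite by Proposition 6.2. We claim that $\mathsf S(a_*)$ holds.

Take $a_i\downarrow a_*$ such that $\mathsf S(a_i)$ holds. Apply Lemma 3.2(c) to $\pm h-a_*\chi$, for countably many cutoffs $\chi$. Along a subsequence, every $a_*$-cluster $C$ of $h$ is a Hausdorff limit of $a_i$-high continua of $h$. These continua are $a_*$-high for $h'$. Only finitely many $a_*$-clusters of $h'$ exceed any given diameter, so $C$ lies in one of them. By symmetry, $\mathsf S(a_*)$ holds.

Proposition 7.1 now forces $a_*=0$. So $h$ and $h'$ have the same clusters. Taking $h'$ to be a conditionally independent copy of $h$ given $W$ shows that $(C_k)$ is $\sigma(W)$-measurable.

### The clusters determine $W$ and $M_\gamma$

For $W$ this is known, but the following short argument covers both cases. Let $\Phi$ be either observable. It is a local and even function of the field.

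By locality, $\Delta_k=\Phi(h)-\Phi(h-2\sigma_k\nu_k)$ is supported on $C_k$, and is unchanged when one other sign is flipped. By the zero–one law, it is a function of $((C_i)_i,\sigma_k)$. Flipping $\sigma_k$ alone changes its sign, whereas flipping all the signs preserves it. Hence $\Delta_k=0$. A second use of the zero–one law shows that $\Phi(h)$ is a function of $(C_i)_i$.

### $M_\gamma$ determines $W$

We square the estimator of [BSS]. Put $b=\gamma\sqrt{2\pi}$, and let $x$ range over a compact subset of $\mathbb D$. Let $h^x$ be the zero-boundary part of $h$ in $B(x,\sqrt\varepsilon)$, and set
$$\xi^\pm(x)=b^{-1}\log\Big(\varepsilon^{-2-\gamma^2/2}\mu^\pm_\gamma(h^x)\big(B(x,\varepsilon)\big)\Big)\mp h^x_\varepsilon(x).$$
These variables depend only on $h^x-h^x_\varepsilon(x)$ in $B(x,\varepsilon)$. They are therefore independent of $(h^x_\varepsilon(x),\,h-h^x)$. They have a common mean $\alpha_\varepsilon$ and a common variance $v_\varepsilon$. By scaling, and because chaos has finite positive and negative moments of small order, all their moments are bounded uniformly in $\varepsilon$.

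Let $s$ be the sign of $h_\varepsilon(x)$, and put $\xi=\xi^s(x)-\alpha_\varepsilon$. Then
$$Z_\varepsilon(x):=b^{-1}\log\Big(\varepsilon^{-2-\gamma^2/2}M_\gamma\big(B(x,\varepsilon)\big)\Big)-\alpha_\varepsilon=|h_\varepsilon(x)|+\xi+R,$$
where
$$|R|\le\operatorname*{osc}_{B(x,\varepsilon)}(h-h^x)+b^{-1}\log\Big(1+e^{-2b|h_\varepsilon(x)|+b|\xi^+-\xi^-|}\Big).$$
The oscillation is $O(\sqrt\varepsilon)$ in every $L^p$. The second term, multiplied by $1+|h_\varepsilon(x)|$, is $\lesssim(1+|\xi^+-\xi^-|)^2$. This product also tends to $0$ in probability, because $|h_\varepsilon(x)|\to\infty$ in probability. Hence, uniformly in $x$,
$$Z_\varepsilon(x)^2=h_\varepsilon(x)^2+v_\varepsilon+\omega_\varepsilon(x)+o_{L^1}(1),\qquad\omega_\varepsilon(x):=2|h_\varepsilon(x)|\,\xi+\xi^2-v_\varepsilon.$$

The variable $\omega_\varepsilon(x)$ has mean zero given $(h^x_\varepsilon(x),\,h-h^x)$. So it is uncorrelated with $\omega_\varepsilon(x')$ when $|x-x'|>2\sqrt\varepsilon$. Its second moment is $O(\log\frac1\varepsilon)$. Therefore $(\omega_\varepsilon,f)\to0$ in $L^2$ for every test function $f$, and
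$$(W,f)=\lim_{\varepsilon\to0}\Big(Z_\varepsilon^2-v_\varepsilon-\tfrac1{2\pi}\log\tfrac1\varepsilon,\ f\Big)\quad\text{in probability.}$$
The right side is a function of $M_\gamma$.

We have shown that $\sigma((C_k))\subset\sigma(W)\subset\sigma(M_\gamma)\subset\sigma((C_k))$. The description of the conditional law follows from (I1). ∎
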